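# Delort solutions of the two-dimensional Euler equations need not conserve energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct weak solutions of the unforced Euler equations in the plane whose vorticity is non-negative and whose energy is, up to an additive constant, any prescribed Lipschitz function of time. The vorticity is compactly supported, renormalized, smooth away from one point, and continuous in time with values in $L^p$, for any given $p<9/8$. The proof does not use convex integration. The energy is carried to the singular point by an infinite chain of resonant rings of vortices.

## 1. Introduction

Let $K(x)=x^\perp/|x|^2$. The Euler equations in $\mathbb R^2$ read
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\tfrac1{2\pi}K*\omega .\tag{1}$$
A *weak solution* satisfies, for all $\chi\in C_c^\infty(\mathbb R^2)$,
$$\frac d{dt}\int\chi\,\omega=\frac1{4\pi}\iint K(x-y)\cdot(\nabla\chi(x)-\nabla\chi(y))\,\omega(x)\omega(y)\,dx\,dy .\tag{2}$$
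For $\omega\in L^\infty_t(L^1\cap L^p)$ with $p>1$, this is equivalent to the distributional equation for $u$ [Sc]. The solution is *renormalized* if $\partial_t\mathcal F(\omega)+\operatorname{div}(u\mathcal F(\omega))=0$ for all bounded $\mathcal F\in C^1(\mathbb R)$. Its *energy* is
$$H(\omega)=-\frac1{4\pi}\iint\log|x-y|\,\omega(x)\omega(y)\,dx\,dy .$$
This is the finite part of the kinetic energy. For compactly supported vorticity,
$$H(\omega(t))-H(\omega(0))=\tfrac12\int\big(|u(t)|^2-|u(0)|^2\big)\,dx .$$

Delort [De] proved global existence of weak solutions whose vorticity is a non-negative measure in $H^{-1}$. Brzeźniak and Maurelli [BM] extended his theorem to transport noise. They record as an open problem whether deterministic solutions in Delort's class conserve or dissipate energy.

### Previous results

- Weak solutions with vorticity in $L^\infty_tL^{3/2}$ conserve energy. So do vanishing viscosity limits with initial vorticity in $L^p$, $p>1$ [CLNS]. For Delort data, the viscous dissipation vanishes in the inviscid limit [DP, ELN].
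- Bruè, Colombo and Kumar [BCK] conjectured that conservation can fail for every $p<3/2$. They proved this on the torus for $p=1+1/6500$, by convex integration. To my knowledge this is the best known exponent. Their solutions change sign and are not renormalized. Li [Li] adapted the scheme to obtain solutions in the plane for vortex sheet data of arbitrary sign.
- Choi [Ch], Hou, Qin, Song and Zhang [HQSZ], and Coiculescu [Co] recently obtained non-uniqueness of renormalized solutions, in [Co] with non-negative vorticity. These vorticities lie in $L^{3/2}$, which is the conservative range.

I know of no previous non-conservative solution in $L^\infty_tL^p$, $p>1$, that is renormalized, and of none in Delort's class with vorticity of one sign.

### New results

**Theorem 1.** Let $1<p<9/8$ and $T>0$, and let $E:[0,T]\to\mathbb R$ be Lipschitz. There is a compactly supported weak solution $\omega\in C([0,T];L^p(\mathbb R^2))$ of (1) such that:

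1. $\omega\ge0$;
2. on $[0,T]\times(\mathbb R^2\setminus\{0\})$, $\omega$ is a classical solution and is smooth in space;
3. $\omega$ is renormalized, and each $\omega(t)$ is a rearrangement of $\omega(0)$;
4. $H(\omega(t))-H(\omega(0))=E(t)-E(0)$ for all $t\in[0,T]$.

**Corollary 2.** For $1<p<9/8$ there is a compactly supported $\omega_0\in L^p$, $\omega_0\ge0$, with the following property. For every $s\in[0,1]$ there is a global, non-negative, renormalized weak solution $\omega^s\in L^\infty(0,\infty;L^1\cap L^p)$ with datum $\omega_0$ and
$$H(\omega^s(t))=H(\omega_0)-\min(t,s).$$

Thus energy conservation fails in Delort's class, even when the distribution function of the vorticity is conserved and the singular set is one point. Theorem 1 also proves the planar form of the conjecture in [BCK] for $p<9/8$.

The range $9/8\le p<3/2$ remains open. The construction uses rotational symmetry of high order and does not cover the torus. The non-conservative solutions are not the ones obtained by mollifying the datum, which for $L^p$ data conserve energy.

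### The mechanism

We place concentric regular $n$-gons of vortices on circles that shrink geometrically, each rotating twice as fast as the previous one. Any three consecutive rings are then in resonance, as in the Laplace resonance of Jupiter's moons. Once phase-locked, the rings act as a train of gears.

The power that ring $q$ can transmit is proportional to its frequency times the square of its circulation. We choose the circulations so that this quantity does not tend to zero. The energy flux into the origin then becomes a free function of time, much as energy can escape to infinite frequency in dyadic models.

Sections 2–4 treat point vortices, by classical averaging. Section 5 shows that a small smooth vortex stays small for a long time. Section 6 couples the two by a Lyapunov–Perron fixed point argument. Infinite hierarchies of concentrated vortices with selected unstable coordinates also appear in [Ch, HQSZ], where they transmit an instability rather than energy.

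**Conventions.** Fix $p$, and fix $\theta\in(0,1/10)$ with
$$(9+20\theta)(1-1/p)<1 .\tag{3}$$
We identify $\mathbb R^2$ with $\mathbb C$. In Sections 2–4, $n$ is a large integer, and the constants in $C$ and $O(\cdot)$ do not depend on $n$, on the index $q$, or on the configuration. The symbol $o(\cdot)$ refers to $n\to\infty$, with the same uniformity.

Sequences are indexed by $q\ge0$. We write $(Sx)_q=x_{q-1}$, with $x_{-1}=0$, and $(S^*x)_q=x_{q+1}$. We use the norm
$$\|x\|_*=\sup_q2^{-(1+\theta)q}|x_q| .$$

## 2. Rings of point vortices

Set
$$g=\tfrac12\big(1+\tfrac1n\big),\quad\gamma=\sqrt g,\quad b=\frac{n-1}{2n}+\frac\gamma{1-\gamma},\quad\alpha=\frac1{\gamma b},$$
$$\eta=(\gamma/2)^{n/2},\qquad r_q=\sqrt{nb}\,(\gamma/2)^{q/2}.$$
As $n\to\infty$, $\eta\to0$ exponentially and $\alpha\to6\sqrt2-8$. Hence $1-2\alpha\to17-12\sqrt2>0$, and
$$\kappa:=\alpha^2(1-2\alpha)$$
has a positive limit.

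Ring $q$ consists of $n$ vortices of mass $\gamma^q/n$ at the points $e^{2\pi im/n}z_q$. A unit mass at $z'$ induces the velocity $K(z-z')=i/\overline{(z-z')}$. Summing over the roots of unity gives
$$\dot{\bar z}_q=-\frac i{z_q}\Big(\frac{n-1}{2n}\gamma^q+\sum_{j\ne q}\gamma^j\frac{z_q^n}{z_q^n-z_j^n}\Big).$$

Write $z_q=r_qe^{w_q/n}$ and $w_q=\xi_q+i\vartheta_q$. Put $y_0=0$ and, for $q\ge1$ and $j<k$,
$$y_q=(z_q/z_{q-1})^n=\eta e^{w_q-w_{q-1}},\qquad Y_{jk}=\frac{z_k^n}{z_j^n-z_k^n}=\sum_{m\ge1}(y_{j+1}\cdots y_k)^m .$$
The equations become $\dot w=v(w)$, where
$$v_q=i\Omega_q\bar\beta_q,\qquad\Omega_q=2^qe^{-2\xi_q/n},\qquad\beta_q=1+\frac1b\sum_{k>q}\gamma^{k-q}Y_{qk}-\frac1b\sum_{j<q}\gamma^{j-q}Y_{jq}.\tag{4}$$

### The configuration space

With $\vartheta_{-1}=0$, define for $q\ge0$
$$d_{q+1}=\xi_{q+1}-\xi_q,\qquad\phi_q=\pi+\vartheta_{q+1}-3\vartheta_q+2\vartheta_{q-1}.$$
The $\phi_q$ are the resonant angles. The data $(w_0,d,\phi)$ determine $w$ by inverting $1-S$ and $(1-S)(1-2S)$. Since $S$ has norm $2^{-1-\theta}$ for $\|\cdot\|_*$,
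$$\|w-w'\|_*\le C\big(|w_0-w_0'|+\|d-d'\|_*+\|\phi-\phi'\|_*\big).\tag{5}$$

We work on the convex set
$$\mathcal D=\{w:\ |w_0|\le1,\ \ |d_{q+1}|\le\sqrt n\,\eta,\ \ |\phi_q|\le1\ \text{ for all }q\ge0\}.$$
There $|w_q|\le C2^q$, so $\mathcal D$ is compact for $\|\cdot\|_*$, and this norm induces coordinatewise convergence. On $\mathcal D$ we have $|y_q|=\eta(1+o(1))$ and $|\xi_q|\le1+q\sqrt n\eta$. Therefore
$$\tfrac12g^{-q}\le\Omega_q\le2\cdot2^{(1+\theta)q},\qquad|z_q|\ge\tfrac12r_q2^{-\theta q}.\tag{6}$$

All functions on $\mathcal D$ below are explicit, and are differentiated termwise. Let $\partial_j$ be the gradient in $w_j$, and put
$$Dc\cdot x=\sum_j\partial_jc\cdot x_j,\qquad\mathcal Lc=Dc\cdot v .$$

A *linear term* at level $q$ is a combination of the $y_j$ and $\bar y_j$ with $|j-q|\le C$, with bounded constant coefficients. A *corrector* at level $q$ is a function $c$, continuous together with its partial derivatives, such that
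$$c=\text{linear term}+O(\eta^2),\qquad|\partial_jc|\le C\eta\,3^{-|j-q|}.$$
Since $2^{1+\theta}<3$, a sequence $c=(c_q)$ of correctors satisfies
$$\|Dc\cdot x\|_*\le C\eta\|x\|_* .\tag{7}$$

### Balance laws

Define
$$a_q=\xi_q+\frac1b\sum_{j<q}\gamma^{j-q}\log|1-(z_q/z_j)^n|,\qquad W_q=(1-g)\sum_{k\ge0}g^ka_{q+k},$$
$$P_q=\frac n2\log\Big[\big(1-\tfrac g2\big)\sum_{k\ge0}\big(\tfrac g2\big)^ke^{2\xi_{q+k}/n}\Big].$$
Here $W_q$ measures the energy of the rings $q,q+1,\dots$, and $P_q$ measures their angular momentum. The corresponding fluxes are
$$\Pi_q=\frac1b\sum_{j<q\le k}\gamma^{j+k-2q}\operatorname{Re}(Y_{jk}v_j),\qquad\Theta_q=\frac1b\sum_{j<q\le k}\gamma^{j+k-2q}\operatorname{Im}Y_{jk}.$$

**Lemma 3.** On $\mathcal D$,
$$\mathcal La_q=\Pi_q-g\Pi_{q+1},\qquad\mathcal LP_q=-\big(1-\tfrac g2\big)2^qe^{-2P_q/n}\Theta_q .$$

*Proof.* We have $\mathcal L\xi_q=\operatorname{Re}v_q$ and $\mathcal L\log|1-(z_q/z_j)^n|=\operatorname{Re}[Y_{jq}(v_j-v_q)]$. Using $\operatorname{Re}(\beta_qv_q)=0$,
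$$\mathcal La_q=\frac1b\sum_{j<q}\gamma^{j-q}\operatorname{Re}(Y_{jq}v_j)-\frac1b\sum_{k>q}\gamma^{k-q}\operatorname{Re}(Y_{qk}v_q)=\Pi_q-g\Pi_{q+1}.$$
Next, $\mathcal Le^{2\xi_j/n}=\frac2n2^j\operatorname{Im}\beta_j=\frac2n2^j(g\Theta_{j+1}-\Theta_j)$. The $\Theta_j$ are bounded, so the series for $\mathcal LP_q$ telescopes. ∎

Put
$$X_q=P_q-W_q,\qquad A_g(s)=(1-gs)(1-gs/2).$$
Adding a constant to all the $\xi_j$ does not change $X_q$, and the sequence $X$ is bounded on $\mathcal D$.

The function $a_q-\xi_q$ is a corrector. So is $P_q-(1-\frac g2)\sum_k(\frac g2)^k\xi_{q+k}$, by Taylor's formula and the bound $|\xi_{q+k}-\xi_q|\le k\sqrt n\eta$. Hence, up to correctors,
$$A_g(S^*)X=\big(1-\tfrac g2\big)(1-gS^*)\xi-(1-g)\big(1-\tfrac g2S^*\big)\xi=\tfrac g2(1-S^*)\xi .$$

Given real correctors $c_q$, define
$$\tilde X_q=X_q+c_q,\qquad F_q=\mathcal L(P_q+c_q)-(1-g)\Pi_q .\tag{8}$$
By the preceding identity and Lemma 3, there are correctors $c_q''$ such that
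$$(A_g(S^*)\tilde X)_q=-\tfrac g2d_{q+1}+c_q'',\qquad(A_g(S^*)F)_q=\mathcal L\big(-\tfrac g2d_{q+1}+c_q''\big).\tag{9}$$

The series for $\mathcal LW_q$ need not converge, so $F_q$ is only a formal derivative of $\tilde X_q$. The operator $A_g(S^*)$ annihilates the sequence $(g^{-q})$. Thus (9) remains true if a multiple of $g^{-q}$ is added to $F_q$. This is the freedom we shall use.

## 3. Averaging

**Proposition 4.** There are real correctors $c_q,c_q'$, equal to zero for $q<3$, with the following property. Define $\tilde X$ and $F$ by (8), and put $\tilde\phi_q=\phi_q+c_q'$. Then on $\mathcal D$, for $q\ge3$,
$$F_q=g\kappa\eta^3\Omega_q\big(\sin\phi_q-\tfrac12\sin\phi_{q-1}+o(1)\big),\tag{10}$$
$$\mathcal L\tilde\phi_q=\frac8{gn}\Omega_q\Big[\big((1-S/2)A_g(S^*)\tilde X\big)_q+O(n\eta^2)\Big].\tag{11}$$

*Proof.* Fix $q\ge3$ and let $\mathcal M=(i\Omega_{q-1})^{-1}\mathcal L$. For complex functions, write $f\equiv f'$ if
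$$\operatorname{Im}(f-f')=\Omega_{q-1}^{-1}\mathcal Lc+o(\eta^3)$$
for some real corrector $c$. This relation respects linear combinations with bounded real coefficients. Real functions are $\equiv0$, and $\mathcal Mc\equiv0$ for every complex corrector $c$.

*Step 1: expansions.* From (4),
$$\beta_j=1+g\alpha(y_{j+1}+y_{j+1}^2+\gamma y_{j+1}y_{j+2})-\alpha(y_j+y_j^2+\gamma^{-1}y_{j-1}y_j)+O(\eta^3).$$
Also $\mathcal Ly_j=i\Omega_{j-1}y_j(2e^{-2d_j/n}\bar\beta_j-\bar\beta_{j-1})$, and $d_j/n=o(\eta)$. So for $|j-q|\le2$,
$$\mathcal My_j=2^{j-q}y_j\big(1+\bar L_j+o(\eta)\big),\qquad\mathcal M\bar y_j=-\overline{\mathcal My_j},\tag{12}$$
where
$$L_j=2g\alpha y_{j+1}-(2+g)\alpha y_j+\alpha y_{j-1}.$$
For $j=q$ we need one more order:
$$\mathcal My_q=y_q\big(1+\bar L_q+\bar Q_q-\tfrac4nd_q+o(\eta^2)\big).\tag{13}$$
Here $Q_q$ is a real combination of monomials $y_j^2$ and $y_jy_{j+1}$ with indices between $q-2$ and $q+2$. The coefficient of $y_{q-1}^2$ in $Q_q$ is $\alpha$.

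*Step 2: cubic monomials.* Give $y_j$ the frequency $2^j$ and $\bar y_j$ the frequency $-2^j$. By (12), a cubic monomial with indices in $[q-2,q+2]$ and non-zero total frequency is $\equiv0$.

Every monomial below contains the factor $y_q$. The only cubic monomials of frequency zero with this factor are $R_q$ and $\bar R_{q-1}$, where $R_j=y_j^2\bar y_{j+1}$. Since $\arg R_j=\pi-\phi_j$,
$$\operatorname{Im}R_j=\eta^3(\sin\phi_j+o(1)).\tag{14}$$

*Step 3: quadratic monomials.* By (12), up to $o(\eta^3)$,
$$\begin{aligned}
\mathcal M(y_q^2)&=2y_q^2(1+\bar L_q),\\
\mathcal M(y_qy_{q\pm1})&=y_qy_{q\pm1}\big(1+2^{\pm1}+\bar L_q+2^{\pm1}\bar L_{q\pm1}\big),\\
\mathcal M(y_q\bar y_{q\pm1})&=y_q\bar y_{q\pm1}\big(1-2^{\pm1}+\bar L_q-2^{\pm1}L_{q\pm1}\big).
\end{aligned}$$
The left sides are $\equiv0$. Discarding the cubic terms of non-zero frequency gives
$$y_q^2\equiv-2g\alpha R_q,\quad y_qy_{q\pm1}\equiv0,\quad y_q\bar y_{q+1}\equiv-2\alpha R_q,\quad y_q\bar y_{q-1}\equiv-2\alpha\bar R_{q-1}.\tag{15}$$
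Also $y_q\bar y_q\equiv0$, because it is real.

*Step 4: terms with a factor $1/n$.* Let $\zeta$ be either $d_q$ or $P_q-\xi_{q-1}$. We claim that
$$\zeta y_q/n\equiv0 .\tag{16}$$
We have $|\zeta|\le C\sqrt n\eta$, and $\zeta y_q/n$ is a corrector. By (4) and Lemma 3, $\Omega_{q-1}^{-1}\mathcal L\zeta$ is, up to $O(\eta^2)$, a bounded real combination of the $\operatorname{Im}y_j$ with $|j-q|\le1$. Therefore
$$0\equiv\mathcal M(\zeta y_q/n)=\frac{\zeta y_q}n+\frac1n\sum_{|j-q|\le1}t_j\,y_q(y_j-\bar y_j)+o(\eta^3)$$
with bounded real constants $t_j$. By (15), the middle term is equivalent to a function of size $O(\eta^3/n)$. This proves (16).

*Step 5: the fluxes.* By (13), (15) and (16),
$$y_q\equiv-y_q\bar L_q-y_q\bar Q_q\equiv4g\alpha^2R_q+(2\alpha^2-\alpha)\bar R_{q-1}.$$
Consequently
$$\alpha(y_q+y_q^2)\equiv-\kappa(2gR_q+\bar R_{q-1}).$$

By Lemma 3 and (4), $\mathcal LP_q=-(2-g)\Omega_{q-1}\operatorname{Im}\mathcal A$ and $\Pi_q=-\Omega_{q-1}\operatorname{Im}\mathcal B$, where
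$$\mathcal A=\frac{e^{-2(P_q-\xi_{q-1})/n}}b\sum_{j<q\le k}\gamma^{j+k-2q}Y_{jk},\qquad\mathcal B=\frac1b\sum_{j<q\le k}\gamma^{j+k-2q}\frac{\Omega_j}{\Omega_{q-1}}Y_{jk}\bar\beta_j .$$
Expand these to third order. The exponential in $\mathcal A$ may be replaced by $1$, by (16). Up to $o(\eta^3)$, the pairs $(j,k)\ne(q-1,q)$ contribute only real multiples of $y_qy_{q\pm1}$ and of cubic monomials of non-zero frequency. The pair $(q-1,q)$ gives
$$\mathcal A\equiv\alpha(y_q+y_q^2)\equiv-\kappa(2gR_q+\bar R_{q-1}),$$
$$\mathcal B\equiv\alpha(y_q+y_q^2)-\alpha^2y_q(\bar y_{q-1}+\bar y_{q-1}^2)\equiv-\kappa(2gR_q+2\bar R_{q-1}).$$
Thus $(1-g)\mathcal B-(2-g)\mathcal A\equiv g\kappa(2R_q+\bar R_{q-1})$. Let $c_q$ be minus the corrector in this equivalence. Then (10) follows from (14) and $\Omega_q=2\Omega_{q-1}(1+o(1))$.

*Step 6: the angles.* Since $\mathcal L\vartheta_j=\Omega_j\operatorname{Re}\beta_j$,
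$$\Omega_q^{-1}\mathcal L\phi_q=-\tfrac4n\big(d_{q+1}-\tfrac12d_q\big)+\text{real linear term}+O(\eta^2).$$
Substitute for $d_{q+1}$ and $d_q$ from (9). The correctors $c''$ change only the linear term and the remainder. By (12), the resulting linear term equals $-\Omega_q^{-1}\mathcal Lc_q'+O(\eta^2)$ for some real linear term $c_q'$. This proves (11). ∎

## 4. Hyperbolic coordinates

**Lemma 5.** Let $n$ be large. Any values $(w_0,\tilde\phi,\tilde X)$ with $|w_0|\le1$, $\|\tilde\phi\|_\infty\le1/2$ and $\|\tilde X\|_\infty\le\eta$ are attained at exactly one $w\in\mathcal D$. The map $(w_0,\tilde\phi,\tilde X)\mapsto w$ is Lipschitz for $\|\cdot\|_*$.

*Proof.* The operator $A_g(S^*)$ is injective on bounded sequences. By (9), we must therefore solve
$$\phi_q=\tilde\phi_q-c_q'(w),\qquad d_{q+1}=\tfrac2g\big(c_q''(w)-(A_g(S^*)\tilde X)_q\big).\tag{17}$$
The right sides are bounded by $1/2+C\eta$ and $C\eta$ respectively. Together with the given $w_0$, they define a map of $\mathcal D$ into itself. By (5) and (7) this map is a contraction, and it is Lipschitz in the data. ∎

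For a real number $h$ and a bounded complex sequence $\epsilon$, both depending on time, consider the system
$$\dot w_0=v_0+\epsilon_0,\qquad\dot{\tilde\phi}_q=D\tilde\phi_q\cdot(v+\epsilon),\qquad\dot{\tilde X}_q=F_q+D\tilde X_q\cdot\epsilon+g^{-q}h .\tag{18}$$
The right sides are evaluated at the point $w$ given by Lemma 5. Note that $|D\tilde\phi_q\cdot\epsilon|+|D\tilde X_q\cdot\epsilon|\le C\|\epsilon\|_\infty$.

**Lemma 6.** Suppose a path $(w_0,\tilde\phi,\tilde X)$ satisfies the bounds of Lemma 5, is Lipschitz for $\|\cdot\|_*$, and solves (18) almost everywhere. Then $\dot w=v(w)+\epsilon$ almost everywhere, whatever the function $h$.

*Proof.* Let $\Delta=\dot w-v-\epsilon$. Then $\Delta_0=0$, and $\|\Delta\|_*<\infty$ by Lemma 5 and (6). Differentiate (17) in time, and use (18) and (9). The term containing $h$ drops out, and we obtain
$$D\phi_q\cdot\Delta=-Dc_q'\cdot\Delta,\qquad Dd_{q+1}\cdot\Delta=\tfrac2gDc_q''\cdot\Delta .$$
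By (5) and (7), $\|\Delta\|_*\le C\eta\|\Delta\|_*$. Hence $\Delta=0$. ∎

A linear change of variables makes (18) diagonally dominant. Put $A(s)=(1-s/2)(1-s/4)$ and
$$\nu=\Big(\frac{35}{2ng\kappa\eta^3}\Big)^{1/2},\qquad\lambda=\nu g\kappa\eta^3=\frac{35}{2n\nu},$$
$$\Phi=A(S)\tilde\phi,\qquad\Xi=\nu A(S)\tilde X,\qquad U^\pm=\Phi\pm\Xi .$$
The operator $A(S)^{-1}$ has norm at most $8/3$ for both $\|\cdot\|_\infty$ and $\|\cdot\|_*$. Also $\nu^{-1}=o(\eta)$. So Lemma 5 applies whenever $\|U^\pm\|_\infty\le1/10$.

**Lemma 7.** There is $\delta\in(0,1/10)$ such that, for every large $n$, there is $\epsilon_*>0$ with the following property. Suppose $|w_0|\le1$, $\|U^\pm\|_\infty\le\delta$, $\|\epsilon\|_\infty\le\epsilon_*$ and $|h|\le\epsilon_*$. Then, for $q\ge5$, the equations for $U_q^\pm$ given by (18) read
$$\dot U_q^\pm=\pm\lambda\Omega_q(U_q^\pm+N_q^\pm),\qquad|N_q^\pm|\le\delta .\tag{19}$$

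*Proof.* We have
$$\sin\phi_q=\tilde\phi_q+O(\delta^3)+o(1),\qquad g=\tfrac12+o(1),\qquad\nu n\eta^2=o(1).$$
Apply $A(S)$ to (10) and (11). Since $\Omega_{q-1}/\Omega_q=\frac12+o(1)$, moving $A(S)$ past the factor $\Omega_q$ turns it into $A(S/2)$, up to $o(1)$ in the coefficients. We use the identities
$$A(s/2)(1-s/2)=(1-s/8)A(s),$$
$$(1-s/8)A(s^{-1})=\tfrac{35}{32}\big(1-\tfrac4{35}s-\tfrac7{10}s^{-1}+\tfrac4{35}s^{-2}\big).$$
For $q\ge5$ no boundary terms occur, and we get
$$\dot\Phi_q=\lambda\Omega_q\big(\Xi_q-\tfrac4{35}\Xi_{q-1}-\tfrac7{10}\Xi_{q+1}+\tfrac4{35}\Xi_{q+2}+\text{error}\big),$$
$$\dot\Xi_q=\lambda\Omega_q\big(\Phi_q-\tfrac18\Phi_{q-1}+\text{error}\big).$$
Since $1\le g^{-q}\le2\Omega_q$, the errors are at most $C\delta^3+o(1)+C_n\epsilon_*$.

The hypothesis on $U^\pm$ says that $|\Phi_j|+|\Xi_j|\le\delta$ for all $j$. So the off-diagonal terms in the two equations together are at most
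$$\big(\tfrac18+\tfrac7{10}+\tfrac4{35}\big)\delta=\tfrac{263}{280}\delta .$$
Choose $\delta$ small, then $n$ large, then $\epsilon_*$ small. ∎

## 5. One vortex core in an external field

The next lemma combines concentration by energy, as in [Tu, Me], with the iteration of [MP] and [ISG] for the mass far from the centre. Fix a radial non-increasing probability density $f_*\in C_c^\infty(B_{1/2})$.

**Lemma 8.** There is $C_*$, depending only on $f_*$, with the following property. Let $M\ge1$ and $0<\iota<2/3$. Let $\sigma$ be small enough in terms of $M$ and $\iota$, and let $\tau\le\sigma^{\iota-2/3}$. Suppose $\psi\in C([0,\tau];C^\infty(\bar B_1))$ satisfies $|\nabla^2\psi|+|\nabla^3\psi|\le M$, and $\nabla^2\psi$ is $M$-Lipschitz in time. Then the problem
$$\partial_tf+(K*f+\nabla^\perp\psi-V)\cdot\nabla f=0,\qquad V(t)=\int f\,\nabla^\perp\psi,\qquad f(0)=\sigma^{-2}f_*(\cdot/\sigma)$$
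has a unique classical solution on $[0,\tau]$. It is smooth in space and satisfies
$$\operatorname{supp}f\subset\bar B_{1/2},\quad\int xf=0,\quad\int|x|^2f\le C_*\sigma^2,\quad\Big|\frac d{dt}\int\chi f\Big|\le\|\nabla^2\chi\|_{L^\infty(B_1)}\tag{20}$$
for all $\chi\in C^2(\bar B_1)$. As a path of measures, $f$ depends continuously on $\psi$.

*Proof.* Subtracting the affine part of $\psi$ at $0$ does not change the equation. So we may assume $|\psi|+|\partial_t\psi|\le M|x|^2$.

Multiply $\psi$ by a cutoff supported in $B_1$ and equal to $1$ on $B_{3/4}$. The drift $V$ is constant in space and is a Lipschitz functional of the flow map. The standard Lagrangian iteration [MP, §2.3] therefore gives existence, uniqueness, smoothness and continuous dependence. The estimates below show that the cutoff plays no role. The definition of $V$ gives $\int xf=0$.

Fix an integer $k\ge4/\iota$ and put $\rho_j=8^j\sigma^{1/3}$. We work on the maximal time interval on which $\operatorname{supp}f\subset B_{\rho_{k+1}}$. Constants $C$ may depend on $M$ and $\iota$. Let $I=\sup_t\int|x|^2f$ on this interval. Since $f$ is centred, $|V|\le CI$.

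*Step 1: the second moment.* Put
$$\mathcal E(f,f')=-\iint\log(|x-y|/\sigma)\,f(x)f'(y),\qquad\mathcal E_0=\mathcal E(f(0),f(0)).$$
Since $\int f\,K*f=0$ and $V\cdot\int f\nabla\psi=0$,
$$\frac d{dt}\Big(\int\psi f-\tfrac12\mathcal E(f,f)\Big)=\int f\,\partial_t\psi .$$
Hence $\mathcal E_0-\mathcal E(f,f)\le C\sigma^{\iota-2/3}I$.

As $f\le\|f_*\|_\infty\sigma^{-2}$, we have $\int\log^+(\sigma/|x-y|)f(y)\,dy\le C_1$, with $C_1$ depending only on $f_*$. Let
$$\mathcal G=\Big\{x:\ -\int\log(|x-y|/\sigma)f(y)\,dy\ge-C_1-1\Big\}.$$
Put $f_1=f\mathbf 1_{\mathcal G}$, $f_2=f-f_1$ and $m=\int f_2$.

The symmetric decreasing rearrangement of $f_1$ is at most $f(0)$, and the kernel of $\mathcal E$ is non-negative on $(\operatorname{supp}f(0))^2$. The Riesz rearrangement inequality thus gives $\mathcal E(f_1,f_1)\le\mathcal E_0$. Therefore
$$\mathcal E(f,f)=\mathcal E(f_1,f_1)+\mathcal E(f,f_2)+\mathcal E(f_1,f_2)\le\mathcal E_0-(C_1+1)m+C_1m .$$
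It follows that $m\le C\sigma^{\iota-2/3}I$.

For $x\in\mathcal G$ we have $\int\log^+(|x-y|/\sigma)f(y)\,dy\le2C_1+1$. So the ball of radius $C_2\sigma$ about $x$, where $C_2=e^{3(2C_1+1)}$, carries mass at least $2/3$. Any two such balls meet, and hence $\operatorname{diam}\mathcal G\le2C_2\sigma$. Thus
$$\int|x|^2f=\tfrac12\iint|x-y|^2f(x)f(y)\le2C_2^2\sigma^2+4\rho_{k+1}^2m\le2C_2^2\sigma^2+C\sigma^\iota I .$$
For small $\sigma$ this gives $I\le C_*\sigma^2$, with $C_*=4C_2^2$.

*Step 2: the support.* Let $s(x,t)=|x|e^{\psi(x,t)}$. On $B_{\rho_{k+1}}$ we have $s=|x|(1+O(\sigma^{2/3}))$ and $|\partial_ts|\le C\sigma$. Moreover $(K+\nabla^\perp\psi)\cdot\nabla s=0$.

For $0\le j\le k$, split $f=f_{\rm in}+f_{\rm out}$ at the radius $\rho_j$. Put $m_j=\int f_{\rm out}$, so that $m_j\le I/\rho_j^2\le C\sigma^{4/3}$. Since $|\int yf_{\rm in}|=|\int yf_{\rm out}|\le I/\rho_j$, Taylor's formula gives
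$$|K*f_{\rm in}(x)-K(x)|\le CI/\rho_j^3\le C\sigma\qquad(|x|\ge2\rho_j).$$
The derivative of $s$ along particle paths therefore satisfies
$$D_ts=\nabla s\cdot K*f_{\rm out}+O(\sigma)\qquad(2\rho_j\le|x|\le\rho_{k+1}).\tag{21}$$

Let $\chi_j=\chi_0(s/\rho_j)$, where $\chi_0$ is a smooth monotone function equal to $0$ on $[0,3]$ and to $1$ on $[4,\infty)$. Apply (21), and symmetrize the term containing $K*f_{\rm out}$ as in (2). This gives
$$\frac d{dt}\int\chi_jf\le C\sigma\rho_j^{-1}m_j+C\rho_j^{-2}m_j^2\le C\sigma^{2/3}m_j .$$
The integral vanishes at $t=0$ and dominates $m_{j+1}$. Hence $\sup_tm_{j+1}\le C\sigma^\iota\sup_tm_j$, and so $m_k\le C\sigma^4$.

For $j=k$ we now have $|K*f_{\rm out}|\le C\|f\|_\infty^{1/2}m_k^{1/2}\le C\sigma$. By (21), while a particle is outside $B_{2\rho_k}$, its value of $s$ changes by at most $C\sigma\tau\le C\sigma^\iota\rho_0$. So the support stays in $B_{4\rho_k}$, and the maximal interval is all of $[0,\tau]$.

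*Step 3: time regularity.* In $\frac d{dt}\int\chi f$, the self-interaction contributes at most $\frac12\|\nabla^2\chi\|_\infty$, by symmetrization. The remaining term is
$$\int(\nabla\chi(x)-\nabla\chi(0))\cdot(\nabla^\perp\psi-V)f=O(\sigma^2)\|\nabla^2\chi\|_\infty .\qquad∎$$

## 6. The fixed point

Fix $n$ so large that Lemmas 5–7 hold, that $\eta<1/200$, and that
$$\gamma\,\big[(\gamma/2)^{1/2}\,2^{-3/2-5\theta}\big]^{-2(1-1/p)}<1 .\tag{22}$$
The last condition can be met by (3), since $\gamma\to2^{-1/2}$. From now on, constants may depend on $n$, but not on $q$ or on the small parameter $\sigma$ chosen below. Set
$$\ell_q=\frac{r_q2^{-\theta q}}{20n},\qquad\tau_q=\frac{\gamma^q}{n\ell_q^2}=\tau_0\,2^{(1+2\theta)q},\qquad\sigma_q=\sigma2^{-(3/2+4\theta)q}.$$
By (6), $\ell_q\le|z_q|/(10n)$.

### The ansatz

Let $w\in\mathcal D$, and let $f_q$ be probability measures on $\bar B_{1/2}$. Put $Z_q(x)=z_q+\ell_qx$. Let $\mu^q$ be the sum of the $n$ rotated copies of $\frac{\gamma^q}n(Z_q)_\#f_q$. All these cores lie in disjoint discs.

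For $j<k$ define
$$G_{jk}(x,x')=\log\big|1-(Z_k(x')/Z_j(x))^n\big| .$$
At the point $Z_q(x)$, the cores other than the one at $z_q$ induce the velocity $\ell_q\tau_q\nabla^\perp\psi_q(x)$, where
$$\begin{aligned}\psi_q(x)={}&\sum_{m=1}^{n-1}\int\log\Big|\frac{Z_q(x)-e^{2\pi im/n}Z_q(x')}{z_q}\Big|f_q(dx')+\frac{n\gamma}{1-\gamma}\log\Big|\frac{Z_q(x)}{z_q}\Big|\\&+\sum_{k>q}\gamma^{k-q}\int G_{qk}(x,x')f_k(dx')+\sum_{j<q}\gamma^{j-q}\int G_{jq}(x',x)f_j(dx').\end{aligned}$$

Put $V_q=\int f_q\nabla^\perp\psi_q$ and $\epsilon_q=n\ell_q\tau_qV_q/z_q-v_q(w)$. Then every $\mu^q$ is transported by $K*\sum_j\mu^j$ provided that
$$\dot w_q=v_q+\epsilon_q,\qquad\partial_tf_q+\tau_q(K*f_q+\nabla^\perp\psi_q-V_q)\cdot\nabla f_q=0 .\tag{23}$$
Indeed, the first equation says that $\dot z_q=\ell_q\tau_qV_q$.

For $|x|,|x'|\le1$, the kernels in the first line of $\psi_q$ are smooth functions of $\ell_qx/z_q$ and $\ell_qx'/z_q$. Their derivatives of any fixed order in $(x,x',w_q)$ are therefore bounded uniformly in $q$. Likewise, for derivatives $\partial$ of any fixed order in $(x,x',w_j,w_k)$,
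$$|\partial G_{jk}|\le C(2\eta)^{k-j}.\tag{24}$$

### A compact convex set

Choose $\Lambda$ such that, under the hypotheses of Lemma 7:

- the right sides of the equations for $w_0$ and for $U_q^\pm$, $q<5$, are bounded by $\Lambda$;
- $2\delta\lambda\Omega_q\le\Lambda2^{(1+\theta)q}$ for all $q$.

Put $T_0=\delta/\Lambda$. Fix any measurable $h$ on $[0,T_0]$ with $|h|\le\epsilon_*$.

Let $\mathcal K$ be the set of paths $(w_0,(U_q^\pm),(f_q))$ on $[0,T_0]$ such that:

- $|w_0|\le1$, and $w_0$ is $\Lambda$-Lipschitz;
- $|U_q^\pm|\le\delta$, and $U_q^\pm$ is $\Lambda2^{(1+\theta)q}$-Lipschitz;
- $f_q(t)$ is a centred probability measure on $\bar B_{1/2}$ with second moment at most $C_*\sigma_q^2$;
- $t\mapsto\int\chi f_q(t)$ is $\tau_q\|\nabla^2\chi\|_\infty$-Lipschitz for every $\chi\in C^2(\bar B_1)$.

Give $\mathcal K$ the topology of uniform convergence in time of each coordinate, with the weak-$*$ topology on measures. It is non-empty and convex. It is compact by the theorems of Arzelà–Ascoli and Tychonoff.

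An element of $\mathcal K$ determines a path $w(t)\in\mathcal D$ by Lemma 5, with $|\dot w_j|\le C\tau_j$. It therefore determines $\psi_q$ and $\epsilon_q$. We shall use the bounds
$$\gamma^{j-q}\le2^{|j-q|},\qquad\tau_j/\tau_q\le4^{|j-q|},\qquad\sigma_j^2/\sigma_q^2\le16^{|j-q|}.$$

These bounds and (24) give a constant $M$, independent of $q$ and $\sigma$, such that $|\nabla^2\psi_q|+|\nabla^3\psi_q|\le M$ and $\nabla^2\psi_q$ is $M\tau_q$-Lipschitz in time.

If every $f_j$ is replaced by the Dirac mass at $0$, then $\epsilon_q=0$ by (4). Since the $f_j$ are centred, Taylor's formula gives
$$|\epsilon_q|\le C\tau_q\sum_j(4\eta)^{|j-q|}\sigma_j^2\le C\tau_q\sigma_q^2\le C\sigma^2 .$$

Define $\iota>0$ by $\frac23-\iota=(1+2\theta)/(\frac32+4\theta)$. Choose $\sigma$ so small that $\|\epsilon\|_\infty\le\epsilon_*$, that $\tau_0T_0\le\sigma^{\iota-2/3}$, and that Lemma 8 applies with $M$, $\iota$ and every $\sigma_q$. Then $\tau_qT_0\le\sigma_q^{\iota-2/3}$ for all $q$.

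### The map

Given an element of $\mathcal K$, compute $w,\psi_q,\epsilon_q,\Omega_q$ and $N_q^\pm$ from it. Define a new element, marked by hats, as follows.

- Let $\hat f_q$ be the solution given by Lemma 8, with field $\psi_q$, size $\sigma_q$ and time variable $\tau_qt$.
- Obtain $\hat w_0$, and $\hat U_q^\pm$ for $q<5$, by integrating the right sides of their equations from the initial value $0$.
- For $q\ge5$, put
$$\hat U_q^-(t)=-\int_0^t\lambda\Omega_q(s)\,e^{-\lambda\int_s^t\Omega_q}\,N_q^-(s)\,ds,$$
$$\hat U_q^+(t)=-\int_t^{T_0}\lambda\Omega_q(s)\,e^{-\lambda\int_t^s\Omega_q}\,N_q^+(s)\,ds .$$

By (19), for $q\ge5$ we have $|\hat U_q^\pm|\le\delta$ and $|\partial_t\hat U_q^\pm|\le2\delta\lambda\Omega_q$. Together with (20) and the choice of $\Lambda$ and $T_0$, this shows that the new element lies in $\mathcal K$.

The map is continuous. Indeed, convergence in $\mathcal K$ gives uniform convergence of $w$ in $\|\cdot\|_*$, by Lemma 5. For each $q$, the series defining $\psi_q$, $\epsilon_q$ and the right sides of (18) converge uniformly on $\mathcal K$. Finally, $\hat f_q$ depends continuously on $\psi_q$.

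The Schauder–Tychonoff theorem gives a fixed point. It solves (18), so by Lemma 6 it solves the first equation of (23). It solves the second equation by construction. Since $v_q+\epsilon_q$ is continuous in time, each $w_q$ is $C^1$.

## 7. Proofs of the main results

Put $\mu=\sum_q\mu^q$, $\omega=2\pi\mu$ and $u=K*\mu$. Then $\omega$ is non-negative and compactly supported. For a given $q$ we write
$$\mu_<=\sum_{j<q}\mu^j,\qquad\mu_>=\mu-\mu_< .$$

### Regularity

Each $f_q(t)$ is a rearrangement of $f_q(0)$. Thus $\omega(t)$ is a rearrangement of $\omega(0)$, and
$$\|\mu^q(t)\|_{L^p}=C\gamma^q(\ell_q\sigma_q)^{-2(1-1/p)}.$$
This is summable by (22), so $\omega\in C([0,T_0];L^p)$.

The supports of the $\mu^q$ shrink uniformly to the origin, and $\partial_t\mu^q+u\cdot\nabla\mu^q=0$ by (23). So $\omega$ is a classical solution away from the origin, and is smooth in space there.

To check renormalization we may assume $\mathcal F(0)=0$. Then $\mathcal F(\omega)=\sum_q\mathcal F(2\pi\mu^q)$, and each term solves the continuity equation in the whole plane. Since $u\in L^1_{\rm loc}$, so does the sum, by dominated convergence.

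### The equation across the origin

For $\chi\in C_c^\infty(\mathbb R^2)$,
$$\frac d{dt}\int\chi\mu_<=\frac12\iint K(x-y)\cdot(\nabla\chi(x)-\nabla\chi(y))\,\mu_<(x)\mu_<(y)+\int\nabla\chi\cdot(K*\mu_>)\,\mu_< .$$
By rotational symmetry, $\int(K*\mu_>)\mu_<=0$. So in the last integral we may replace $\nabla\chi(x)$ by $\nabla\chi(x)-\nabla\chi(0)$.

For $x\in\operatorname{supp}\mu_<$ and $y\in\operatorname{supp}\mu_>$ we have $|y|\le\frac34|x|$, and hence $|x||K(x-y)|\le4$. The last integral is therefore $O(\gamma^q)$. Letting $q\to\infty$ gives (2).

### The energy

Write $\langle\mu,\mu'\rangle=\iint\log|x-y|\,\mu(x)\mu'(y)$. Then $H(\omega)=-\pi\langle\mu,\mu\rangle$, and this is the limit of $-\pi\langle\mu_<,\mu_<\rangle$ as $q\to\infty$.

Since $u$ is orthogonal to the gradient of its stream function, $\langle\partial_t\mu_<,\mu\rangle=0$. Hence
$$-\pi\frac d{dt}\langle\mu_<,\mu_<\rangle=2\pi\sum_{j<q\le k}\langle\partial_t\mu^j,\mu^k\rangle .\tag{25}$$
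For $j<k$,
$$\langle\mu^j,\mu^k\rangle=\gamma^k\int\log|x|\,\mu^j+\frac{\gamma^{j+k}}n\iint G_{jk}\,f_jf_k .$$
The first term contributes $O(\gamma^q)$ to the time integral of (25), because $\int|\log|x||\,\mu$ is bounded. For the second term, write
$$\iint G_{jk}\,f_jf_k=\int G_{jk}(0,x')f_k(dx')+\mathcal R_{jk}.$$
Let $\partial'$ be the part of the time derivative that falls on $(w_j,f_j)$, and $\partial''$ the part that falls on $(w_k,f_k)$. Only $\partial'$ occurs in (25). By (24) and the definition of $\mathcal K$,
$$|\mathcal R_{jk}|\le C(2\eta)^{k-j}\sigma_j^2,\qquad|\partial''\mathcal R_{jk}|\le C(2\eta)^{k-j}\sigma_j^2\tau_k,$$
$$\partial'\int G_{jk}(0,x')f_k(dx')=\operatorname{Re}\big(Y_{jk}(v_j+\epsilon_j)\big)+O\big((2\eta)^{k-j}\sigma_k^2\tau_j\big).$$

We use $\partial'\mathcal R_{jk}=\frac d{dt}\mathcal R_{jk}-\partial''\mathcal R_{jk}$ and integrate in time. Since $\sigma_j^2\tau_j\le C$, all terms other than $\operatorname{Re}(Y_{jk}v_j)$ contribute $O((8\eta)^{k-j})$. Moreover $\sum_{j<q\le k}\gamma^{j+k}(8\eta)^{k-j}\le Cg^q$. Therefore
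$$H(\omega(t))-H(\omega(0))=\frac{2\pi b}n\lim_{q\to\infty}g^q\int_0^t\Pi_q\,ds .$$

On the other hand, (8), (18) and $\dot w=v+\epsilon$ give
$$(1-g)\Pi_q=g^{-q}h+\frac d{dt}\big(P_q+c_q-\tilde X_q\big)+O(1).$$
Here $|P_q+c_q-\tilde X_q|\le C(1+q)$. Multiply by $g^q$, integrate, and let $q\to\infty$. We conclude that
$$H(\omega(t))-H(\omega(0))=\frac{2\pi b}{n(1-g)}\int_0^th(s)\,ds .\tag{26}$$

### Proof of Theorem 1

For $a,L>0$, the function $aL^{-2}\omega(x/L,aL^{-2}t)$ is again a solution with properties 1–3. Its energy increments are those of $\omega$ multiplied by $a^2$. Choose $a$ so large that
$$h(t)=\frac{n(1-g)}{2\pi b\,a^2}\,\frac d{dt}E(Tt/T_0)$$
satisfies $|h|\le\epsilon_*$, and construct $\omega$ with this $h$. Choose $L$ with $aL^{-2}=T_0/T$. By (26), the rescaled solution has property 4 on $[0,T]$. ∎

### Proof of Corollary 2

Take $\omega$ from Theorem 1, with $T=1$ and $E(t)=-t$, and let $\omega_0=\omega(0)$. Given $s$, solve (1) from time $s$ with mollifications of $\omega(s)$ as data. These smooth solutions are non-negative. They conserve $H$, the $L^1$ and $L^p$ norms, and the second moment.

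A subsequence converges weakly in $L^1\cap L^p$, at every time, to a global weak solution [DM]. Such a limit of smooth solutions is renormalized [LMN].

The energy passes to the limit. The $L^p$ bound makes the contribution of small $|x-y|$ to $H$ uniformly small, and the second moment does the same for large $|x|+|y|$. On the remaining region the kernel is bounded and continuous. Hence the limit has the constant energy $H(\omega(s))$.

Let $\omega^s$ equal $\omega$ on $[0,s]$ and this limit afterwards. ∎
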